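\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thrm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[On the density of $\Aut F_n$]
{On the density of the automorphism group of a free group in the volume-preserving diffeomorphisms}
\author{Claude}
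\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a compact connected simple Lie group, simply connected or adjoint. The group $\Aut F_n$ acts on $\Hom(F_n,K)=K^n$ and preserves the Haar measure. For $n\geq 3$ we show that every volume-preserving isotopy which respects the obvious symmetries, and is compactly supported in an explicit open set of full measure, consists of $C^\infty$-limits of automorphisms of $F_n$. The automorphisms can be taken arbitrarily deep in the Andreadakis-Johnson filtration and in its Fricke character analogue. For $K=\SU(2)$ we determine all flows in the closure of $\Aut F_n$. The proof rests on a Weierstrass approximation theorem for word maps.

We deduce the closure of each term of the Andreadakis-Johnson filtration among all measure-preserving transformations, and the decomposition of $L^2(K^n)$ into irreducible representations. In particular, the Hilbert completion of the ring of Fricke characters is the sum of exactly three irreducible representations of $\Out F_n$.
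\end{abstract}
\maketitle

\section{Introduction}

Let $F_n$ be the free group with basis $x_1,\ldots,x_n$. An element $x\in F_n$ defines a function
\[ \tr x : \Hom(F_n,\mathrm{SL}(2,\C))\rightarrow \C, \qquad \rho\mapsto \tr\rho(x), \]
its Fricke character. These functions span a $\Q$-algebra $\mathfrak{X}_{\Q}(F_n)$ on which $\Aut F_n$ acts.

Horowitz \cite{Ho2} proved that this gives a faithful action of $\Out F_n$ for $n\geq 3$. Magnus \cite{Mag}, and later Hatakenaka and Satoh \cite{HS}, studied the action through its Taylor expansion at the trivial character. In \cite{HS} this leads to a filtration $\mathcal{E}_n(k)$ of $\Aut F_n$ whose $k$-th term contains the term $\A_n(2k)$ of the Andreadakis-Johnson filtration. Two questions lie behind this work. Which transformations of the characters can be produced by automorphisms of $F_n$? How much of the action is left deep in the filtrations?

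A Fricke character is determined by its restriction to $\SU(2)^n$. So these are also questions about a group of diffeomorphisms of a compact manifold, and they make sense for any compact Lie group $K$. For $n\geq3$, Goldman \cite{Go1} proved that the action on $\SU(2)^n$ is ergodic, and Gelander \cite{Gel} extended this to all connected $K$. Cantat, Dupont and Martin-Baillon \cite{CDM} described the orbit closures and invariant measures when $n$ is large compared with $K$. These results concern orbits. Here we study the closure of the acting group itself. We find that it is infinite dimensional, and that on an open set of full measure it is as large as the volume and the symmetries allow.

Let $K$ be a compact connected Lie group with simple Lie algebra, simply connected or adjoint, and let $Z$ be its center. The symmetries in question form the compact group
\[ \Delta_m:=Z^m\rtimes \Aut K, \]
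which acts on $K^m=\Hom(F_m,K)$. Let $D_m\subset K^m$ be the set of representations with dense image. Let $R_n\subset D_n$ be the set of \emph{redundant} representations, those for which some $n-1$ members of some basis of $F_n$ already generate a dense subgroup. For $m\geq2$ and $n\geq3$, both sets are open and of full measure.

Our first result concerns word maps. The word map $K^m\rightarrow K$ of an element of $[F_m,F_m]$ is equivariant, where $\Delta_m$ acts on $K$ through $\Aut K$.

\begin{thrm}[$=$ Theorem \ref{T-word}]\label{I-1}
Let $m\geq2$. Let $u_t:K^m\rightarrow K$, $0\leq t\leq1$, be a smooth family of equivariant maps with $u_0=1$, all equal to $1$ outside one compact subset of $D_m$. Then $u_1$ is a $C^\infty$-limit of word maps. The words can be taken in any term of the lower central series of $F_m$.
\end{thrm}

Thom \cite{Tho} showed that the constant map $1$ is a uniform limit of non-trivial words, and his theorem is our starting point. As a consequence of Theorem \ref{I-1} we determine the Hausdorff limits of images of word maps (Corollary \ref{C-image}). This is a compact counterpart of a theorem of Lubotzky \cite{Lub} on finite simple groups.

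Our main result is the following.

\begin{thrm}[$=$ Theorem \ref{T-main}]\label{I-2}
Let $n\geq3$ and $k\geq1$. Let $\Phi_t$, $0\leq t\leq1$, be a smooth family of volume-preserving diffeomorphisms of $K^n$ with $\Phi_0=\mathrm{id}$. Assume that they commute with $\Delta_n$ and are the identity outside one compact subset of $R_n$. Then $\Phi_1$ is a $C^\infty$-limit of elements of $\A_n(k)$, and also of elements of $\mathcal{E}_n(k)$.
\end{thrm}

Thus a sequence of automorphisms can tend to the identity at the trivial character, to higher and higher order, while it tends to an essentially arbitrary volume-preserving map elsewhere. The theorem is a compact counterpart of Gilman's theorem \cite{Gil} that $\Aut F_n$ acts on the classes of epimorphisms onto $\mathrm{PSL}(2,p)$ as an alternating or symmetric group. No such density holds for $n=2$, where $\tr[x_1,x_2]$ is invariant.

In the case of Fricke characters we obtain a necessary and sufficient condition.

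\begin{thrm}[$=$ Theorem \ref{T-SU2}]\label{I-3}
Let $K=\SU(2)$ and $n\geq3$. The flow of a smooth vector field on $K^n$ lies in the $C^\infty$-closure of $\Aut F_n$ if and only if the field is $\Delta_n$-invariant, is divergence-free, and vanishes to infinite order on $K^n\setminus D_n$. The same holds with $\A_n(k)$ or $\mathcal{E}_n(k)$ in place of $\Aut F_n$.
\end{thrm}

For general $K$ we do not describe the smooth closure along $K^n\setminus R_n$. This null set plays no role for convergence in measure, and there the answer is complete.

\begin{thrm}[$=$ Theorems \ref{T-weak} and \ref{T-irr}]\label{I-4}
Let $n\geq3$ and $k\geq1$.
\begin{enumerate}
\item The closure of $\A_n(k)$ in the group of invertible measure-preserving transformations of $K^n$ is the centralizer of $\Delta_n$.
\item For an irreducible representation $V_\tau$ of $\Delta_n$, let $\mathcal{H}_\tau$ be the space of equivariant $L^2$-maps $K^n\rightarrow V_\tau$ of mean zero. The $\mathcal{H}_\tau$ are irreducible and pairwise inequivalent unitary representations of $\A_n(k)$.
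\end{enumerate}
\end{thrm}

It follows that the Hilbert completion of the ring of Fricke characters has exactly three irreducible summands under $\Out F_n$ (Corollary \ref{C-three}). Goldman \cite{Go2} posed the corresponding decomposition problem for mapping class groups.

We briefly describe the proofs and the ideas they borrow. A central polynomial gives an element of $\Z[F_m]$ which acts on the Lie algebra of $K$ as a small scalar function $c$. Applying it repeatedly to one of Thom's words, we obtain words close to $\exp(c^j\eta)$ for a fixed map $\eta$. Bernstein polynomials in $c$ combine these words into a one-parameter group of limits. Scalars obtained from the adjoint action appear in Pink's work on compact groups over local fields \cite{Pin}. Extracting flows from a non-discrete group by linearizing a contraction goes back to Nakai \cite{Nak} and others. Theorem \ref{I-1} puts many shears in the closure of $\Aut F_n$. To pass from shears to all divergence-free fields we adapt the method of Anders\'en \cite{And}, in the form given by Kaliman and Kutzschebauch \cite{KK}, and add a localization argument.

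\tableofcontents

\section{Notation and conventions}

The following conventions are in force in all sections.
\begin{itemize}
\item The group $K$ is as in the introduction, $\kk$ is its Lie algebra, and $d:=\dim\kk$. Every automorphism of $K/Z$ comes from a unique automorphism of $K$. We fix an embedding $K\subset\mathrm{U}(\nu)$ and use the operator norm on matrices. The complexification of $K$ is $K_{\C}\subset\mathrm{GL}(\nu,\C)$.
\item We write $\rho=(\rho_1,\ldots,\rho_m)$ with $\rho_i=\rho(x_i)$. An element $w\in F_m$ is identified with its word map $\rho\mapsto\rho(w)$. Since $K/Z$ contains non-abelian free groups, a non-trivial word takes some non-central value.
\item An endomorphism $\sigma$ of $F_m$ acts on $K^m$ by $\hat\sigma(\rho)(x):=\rho(x^\sigma)$. The closure of a subgroup of $\Aut F_m$ means the closure of the corresponding group of maps $\hat\sigma$.
\item An element $(z,\alpha)\in\Delta_m$ sends $\rho$ to $(z_i\alpha(\rho_i))_i$, and acts on $K$ and $\kk$ by $\alpha$. Unless another group is named, \emph{invariant} and \emph{equivariant} refer to $\Delta_m$.
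\item The Haar probability measure $\mu$ of $K^m$ is preserved by $\Delta_m$. It is preserved by Nielsen moves, and hence by $\Aut F_m$. The action of $\Aut F_m$ normalizes that of $\Delta_m$.
\item Spaces of smooth maps carry the $C^\infty$ topology.
\end{itemize}

\section{The filtrations of $\Aut F_n$ and two known results}

We collect here, without proofs, the results that we need about free groups and matrix identities.

Let $\Gamma_m(1)=F_m\supset\Gamma_m(2)\supset\cdots$ be the lower central series. The Andreadakis-Johnson filtration consists of the groups
\[ \A_n(k):=\mathrm{Ker}\big(\Aut F_n\rightarrow\Aut(F_n/\Gamma_n(k+1))\big), \qquad k\geq1. \]
Their elements act trivially on $\Hom(F_n,Z)$, and so commute with $\Delta_n$. Let $J\subset\mathfrak{X}_{\Q}(F_n)$ be the ideal generated by all $\tr x-2$, and let $\mathcal{E}_n(k)$ be the kernel of the action of $\Aut F_n$ on $J/J^{k+1}$.

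\begin{thm}[Hatakenaka and Satoh \cite{HS}]\label{T-HS}
For every $k\geq1$, the group $\mathcal{E}_n(k)$ contains $\A_n(2k)$.
\end{thm}

\begin{thm}[Thom \cite{Tho}]\label{T-Thom}
For every $\nu\geq1$ and $\varepsilon>0$ there is a non-trivial $w\in F_2$ such that $\|w(g,h)-1\|<\varepsilon$ for all $g,h\in\mathrm{U}(\nu)$.
\end{thm}

Such a word can be found in any $\Gamma_m(k)$ with $m\geq2$. Indeed, replacing $w$ by its commutator with a generator that does not commute with it at most doubles $\varepsilon$.

\begin{thm}[Razmyslov; see {\cite[Section 1.4]{Row}}]\label{T-Raz}
There is a multilinear non-commutative polynomial $h(y_1,\ldots,y_l)$ with integer coefficients, alternating in $y_1,\ldots,y_{d^2}$, whose values on real $d\times d$ matrices are scalar and not all zero.
\end{thm}

Left multiplication by a matrix $a$ has trace $d\tr a$ on the $d^2$-dimensional space of matrices. Since $h$ is alternating, we get
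\begin{equation}\label{eq-Raz}
 \sum_{i=1}^{d^2}h(y_1,\ldots,ay_i,\ldots,y_l)=d\,(\tr a)\,h(y_1,\ldots,y_l).
\end{equation}

\section{The space of representations}

In this section $m\geq2$ and $n\geq3$.

\subsection{Dense and redundant representations}

The facts in this subsection are largely known; compare \cite{Gel} and \cite{GM}. The adjoint representation of $K$ is absolutely irreducible. So by Burnside's theorem,
\begin{equation}\label{eq-Burn}
 \text{$\Ad\rho(F_m)$ spans $\End\kk$ for every $\rho\in D_m$.}
\end{equation}

\begin{lem}\label{L-dense}
The complement of $D_m$ is a real algebraic subset of $K^m$ of codimension at least $2$. The group $\Delta_m$ acts freely on $D_m$.
\end{lem}
\begin{proof}
By Jordan's theorem there is $j\geq1$ such that all finite subgroups of $K$ satisfy the law $[x^j,y^j]=1$. A dense subgroup does not satisfy it. If $\Ad\rho(F_m)$ spans $\End\kk$, the Lie algebra of the closure of $\rho(F_m)$ is $0$ or $\kk$. Hence $\rho\notin D_m$ if and only if $\Ad\rho(F_m)$ fails to span or $\rho(F_m)$ satisfies the law. Both conditions are algebraic.

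A proper closed subgroup $H\subset K$ has codimension at least $2$, because a subalgebra of codimension one in a compact Lie algebra is an ideal. The representations conjugate into $H$ form the image of the manifold $K\times_HH^m$, of dimension at most $md-2(m-1)$. There are only countably many conjugacy classes of closed subgroups, so the bound on the codimension follows.

If $(z,\alpha)$ fixes $\rho\in D_m$, then $\alpha$ is trivial on a dense subgroup of $K/Z$. Hence $\alpha=1$ and $z=1$.
\end{proof}

Thus $X_m:=D_m/\Delta_m$ is a manifold of dimension $(m-1)d$, and the projection $q:D_m\rightarrow X_m$ is a principal bundle. We give $X_m$ the smooth positive measure $q_*\mu$. By definition,
\[ R_n=\bigcup_{\sigma\in\Aut F_n}\hat\sigma(D_{n-1}\times K). \]

\begin{lem}\label{L-red}
\begin{enumerate}
\item The set $R_n$ is open, invariant, of full measure and connected. Its fundamental group is finite.
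\item The $\Aut F_n$-orbit of every point of $R_n$ is dense in $K^n$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The set $S:=K^n\setminus R_n$ is invariant and algebraic. Let $S_i\supset S$ be the set of $\rho$ whose coordinates other than $\rho_i$ do not generate a dense subgroup. Then $\dim S_i\leq nd-2$. If $\dim S=nd-2$, there is a point near which $S$ and all $S_i$ are one and the same submanifold of that dimension. Its tangent space contains the tangent spaces of all $n$ factors, which is absurd. So $S$ has codimension at least $3$, and removing it changes neither $\pi_0$ nor $\pi_1$.

(2) We may assume $(\rho_1,\ldots,\rho_{n-1})\in D_{n-1}$. Let $Y$ be the closure of the orbit, and let $Y'$ be the set of $y\in D_{n-1}$ such that $\{y\}\times K$ meets $Y$. For $y\in Y'$, the moves $x_n\mapsto wx_n$ with $w\in F_{n-1}$ show that $\{y\}\times K\subset Y$. Permuting coordinates, we see that $Y'$ then contains every point of $D_{n-1}$ which differs from $y$ in one coordinate. For $y$ outside a proper algebraic subset of $K^{n-1}$, all tuples $(y_1,\ldots,y_i,\rho_{i+1},\ldots,\rho_{n-1})$ lie in $D_{n-1}$, and so $y\in Y'$. Hence $Y=K^n$.
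\end{proof}

\subsection{Characters and scalar operators}

For $w\in F_m$, set $\chi_w(\rho):=\tr\Ad\rho(w)$. This is an invariant function.

\begin{lem}\label{L-char}
Let $\rho\in D_m$.
\begin{enumerate}
\item If $\rho'\in K^m$ and $\chi_w(\rho')=\chi_w(\rho)$ for all $w$, then $\rho'\in\Delta_m\rho$.
\item The differentials $d\chi_w$ span the cotangent space of $X_m$ at $q(\rho)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The representations $\Ad\rho$ and $\Ad\rho'$ are semisimple with equal characters, so $\Ad\rho'=g(\Ad\rho)g^{-1}$ for some $g\in\mathrm{GL}(\kk)$. Then $g\Ad(K)g^{-1}\subset\Ad(K)$, with equality by dimension. Conjugation by $g$ therefore comes from some $\alpha\in\Aut K$, and $\rho_i'\in Z\alpha(\rho_i)$.

(2) A tangent vector at $\rho$ is a cocycle $u:F_m\rightarrow\kk$. Assume that it is killed by all $d\chi_w$. Let $\pi:\R[F_m]\rightarrow\End\kk$ be the surjection given by $\Ad\rho$. The linear map $\partial(w):=\ad u(w)\cdot\pi(w)$ is a derivation along $\pi$, and $\tr\circ\,\partial=0$. For $b\in\mathrm{Ker}\,\pi$ and any $a$ we have $\tr(\partial(b)\pi(a))=\tr\partial(ba)=0$, so $\partial(b)=0$. Thus $\partial$ induces a derivation of $\End\kk$, which is inner. So for some $Y\in\End\kk$,
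\[ \ad u(w)=Y-\pi(w)Y\pi(w)^{-1}. \]
Applying a $K$-equivariant projection $\End\kk\rightarrow\ad\kk$ shows that $u$ is a coboundary. Hence it is tangent to the orbit.
\end{proof}

Let $\mathcal{B}\subset C^\infty(K^m,\End\kk)$ be the real algebra spanned by the maps $\rho\mapsto\Ad\rho(w)$.

\begin{pro}\label{P-scalar}
The closure of $\mathcal{B}$ contains $f\cdot\mathrm{id}$ for every invariant $f\in C_c^\infty(D_m)$.
\end{pro}
\begin{proof}
By a partition of unity, it suffices to treat $f$ supported near the orbit of a given $\rho\in D_m$. Let $\mathcal{T}$ be the real algebra generated by the $\chi_w$. The values of $h$ on $\mathcal{B}$ are invariant scalar functions lying in $\mathcal{B}$. By (\ref{eq-Raz}) their span is a $\mathcal{T}$-module, and by (\ref{eq-Burn}) one of them, say $c$, is non-zero at $\rho$. Thus $c\mathcal{T}\subset\mathcal{B}$.

By Lemma \ref{L-char}(2), finitely many $\chi_w$ form a map $\chi:K^m\rightarrow\R^j$ which embeds an open neighborhood $O$ of $q(\rho)$. We take $O$ so small that $c$ has no zero over it. By Lemma \ref{L-char}(1) and compactness, after adding finitely many $\chi_w$, some open ball $U$ around $\chi(\rho)$ misses $\chi(K^m\setminus q^{-1}(O))$. Then $\chi(K^m)\cap U$ is a closed submanifold of $U$. If $f$ is supported in $\chi^{-1}(U)$, we can write $f/c=\tilde f\circ\chi$ with $\tilde f\in C_c^\infty(U)$. Approximating $\tilde f$ by polynomials, we see that $f$ lies in the closure of $c\mathcal{T}$.
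\end{proof}

\section{The closure of the word maps}

Fix $m\geq2$ and $k\geq2$. Let $\mathfrak{L}$ be the set of $\xi\in C^\infty(K^m,\kk)$ such that $\exp(t\xi)$ lies in the closure of $\Gamma_m(k)$ for all $t\in\R$. In infinite dimensions a non-discrete closed group need not contain a one-parameter subgroup, so the main point is to show $\mathfrak{L}\neq0$.

\subsection{A one-parameter subgroup}

\begin{lem}\label{L-small}
There are $b=\sum_ie_ig_i\in\Z[F_m]$ and a function $c\geq0$ on $K^m$ such that
\[ \sum_ie_i\Ad\rho(g_i)=c(\rho)\cdot\mathrm{id}, \qquad 0<\max c\leq10^{-4}. \]
\end{lem}
\begin{proof}
Take $w\neq1$ as in Theorem \ref{T-Thom}, and $\rho\in D_m$ with $\Ad\rho(w)\neq1$. By (\ref{eq-Burn}) and the simplicity of $\End\kk$, the images at $\rho$ of the elements $g(w-1)g'$ with $g,g'\in F_m$ span $\End\kk$. By multilinearity, some
\[ b_0=h(g(w-1)g',u_2,\ldots,u_l), \qquad g,g',u_i\in F_m, \]
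acts non-trivially at $\rho$. It acts as a real scalar everywhere, bounded by a fixed multiple of $\varepsilon$. Take $\varepsilon$ small and $b:=b_0^2$.
\end{proof}

\begin{pro}\label{P-key}
We have $\mathfrak{L}\neq0$.
\end{pro}
\begin{proof}
Take $b$ and $c$ from Lemma \ref{L-small}, and set $r:=\max c$ and $s:=c/r$. The function $c$ and the identity in the lemma extend holomorphically to $K_{\C}^m$.

\vspace{0.5em}
{\bf Step 1.} \emph{A contracting sequence of words.}
There are $C,\varepsilon_0>0$ such that
\[ \Big\|\log\prod_i\rho(g_i)\exp(e_i\xi)\rho(g_i)^{-1}-c(\rho)\xi\Big\|\leq C\|\xi\|^2 \]
for $\rho$ in a compact neighborhood of $K^m$ in $K_{\C}^m$, and for $\xi\in\kk\otimes\C$ with $\|\xi\|\leq\varepsilon_0$. We take $\varepsilon_0$ so small that this logarithm lies in $\kk\otimes\C$. Choose $0<\varepsilon\leq\min(\varepsilon_0,1)$ with $C\varepsilon\leq r/20$. Choose a non-trivial $w_0\in\Gamma_m(k)$ so close to $1$ that $\log w_0$ takes values in $\kk$ and has norm less than $\varepsilon$ on $K^m$. Define
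\[ w_{j+1}:=\prod_ig_iw_j^{e_i}g_i^{-1}\in\Gamma_m(k), \qquad \xi_j:=\log w_j. \]
Let $\Omega$ be a small open neighborhood of $K^m$ in $K_{\C}^m$ on which $|s|<2$ and $\|\xi_0\|<\varepsilon$. By induction, the $\xi_j$ are holomorphic on $\Omega$, and
\begin{equation}\label{eq-rec}
 \|\xi_{j+1}-c\,\xi_j\|\leq C\|\xi_j\|^2\leq\frac{r}{20}\|\xi_j\|, \qquad \|\xi_j\|\leq\varepsilon(3r)^j.
\end{equation}

Cover $\Omega$ by the open sets $\Omega_0:=\{|s|<1/20\}$ and $\Omega_1:=\{|s|>1/30\}$. On $\Omega_0$, (\ref{eq-rec}) gives
\begin{equation}\label{eq-zero}
 \|\xi_j\|\leq(r/10)^j.
\end{equation}
On $\Omega_1$ it gives $\|c^{-j-1}\xi_{j+1}-c^{-j}\xi_j\|\leq(30C/r)(270r)^j$. So there are a holomorphic map $\eta$ on $\Omega_1$ and a constant $C'$ with
\begin{equation}\label{eq-eta}
 \|c^{-j}\xi_j-\eta\|\leq C'(270r)^j.
\end{equation}
The map $\xi_0$ is real analytic and not identically zero on $K^m$. Hence it is non-zero at some $\rho_*\in K^m$ with $s(\rho_*)>1/2$. At this point (\ref{eq-rec}) gives
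\[ \|\xi_{j+1}\|\geq c\,\|\xi_j\|\big(1-(3r)^j/10\big), \]
and therefore $\eta(\rho_*)\neq0$.

\vspace{0.5em}
{\bf Step 2.} \emph{Real linear combinations.}
Let $\varphi:[0,1]\rightarrow[0,1]$ be smooth, zero on $[0,1/2]$ and positive on $(1/2,1]$. Its Bernstein polynomials
\[ P_N(y):=\sum_{i=0}^{2N}\varphi\Big(\frac{i}{2N}\Big)\binom{2N}{i}y^i(1-y)^{2N-i}=\sum_{j=N}^{2N}a_{N,j}\,y^j \]
converge to $\varphi$ on $[0,1]$ with all derivatives \cite{Lor}. Their coefficients satisfy
\begin{equation}\label{eq-coef}
 \sum_j|a_{N,j}|\,y^j\leq(1+2y)^{2N} \qquad (y\geq0).
\end{equation}
Set $\Xi_N:=\sum_ja_{N,j}r^{-j}\xi_j$. By (\ref{eq-zero}), (\ref{eq-eta}) and (\ref{eq-coef}),
\[ \|\Xi_N\|\leq(9/10)^N \ \text{ on } \Omega_0, \qquad \|\Xi_N-P_N(s)\eta\|\leq C'(25\cdot270r)^N \ \text{ on } \Omega_1. \]
Both bounds tend to zero. The maps are holomorphic, so their derivatives tend to zero locally uniformly too. Hence $\Xi_N$ converges in $C^\infty(K^m,\kk)$ to the map $\xi$ which equals $0$ on $K^m\cap\Omega_0$ and $\varphi(s)\eta$ on $K^m\cap\Omega_1$. Note that $\xi(\rho_*)\neq0$.

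\vspace{0.5em}
{\bf Step 3.} \emph{Return to words.}
Set $M:=3000^N$. Let $n_j$ be the integer obtained by rounding $a_{N,j}r^{-j}/M$ towards zero, and set
\[ v_N:=\prod_{j=N}^{2N}w_j^{n_j}\in\Gamma_m(k). \]
On $\Omega$ we have $S_N:=\sum_j|n_j|\,\|\xi_j\|\leq49^N/M$, by (\ref{eq-rec}) and (\ref{eq-coef}). Expanding the exponentials and the logarithm gives $\log v_N=\sum_jn_j\xi_j+O(S_N^2)$, with an absolute constant. Therefore, on $\Omega$,
\[\begin{split}
 \|M\log v_N-\Xi_N\| &\leq O(MS_N^2)+M\sum_{j\geq N}(3r)^j\\
 &\leq O\big((2401/3000)^N\big)+2(9000r)^N.
\end{split}\]
This tends to zero. By holomorphy again, $M\log v_N\rightarrow\xi$ in $C^\infty(K^m,\kk)$. Hence $v_N^{\lfloor tM\rfloor}\rightarrow\exp(t\xi)$ for every $t\in\R$, and $\xi\in\mathfrak{L}$.
\end{proof}

\subsection{The approximation theorem}

\begin{thm}\label{T-word}
The set $\mathfrak{L}$ contains every equivariant $\xi\in C_c^\infty(D_m,\kk)$. Consequently, Theorem \ref{I-1} holds.
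\end{thm}
\begin{proof}
The set $\mathfrak{L}$ is closed and consists of equivariant maps. It is a vector space by the Lie product formula, applied in each Banach algebra of matrix-valued $C^l$ functions. Since $\Gamma_m(k)$ is normal, $\mathfrak{L}$ is a module over $\mathcal{B}$, and hence over its closure. Since $\Gamma_m(k)$ is preserved by every endomorphism $\sigma$ of $F_m$, the set $\mathfrak{L}$ is also stable under $\xi\mapsto\xi\circ\hat\sigma$.

Let $\rho\in D_m$. As $\sigma$ runs over all endomorphisms, the points $\hat\sigma(\rho)$ form the dense subset $\rho(F_m)^m$ of $K^m$. So by Proposition \ref{P-key} some element of $\mathfrak{L}$ is non-zero at $\rho$. By (\ref{eq-Burn}) there are $\zeta_1,\ldots,\zeta_d\in\mathfrak{L}$ whose values form a basis of $\kk$ at $\rho$, and hence on an invariant neighborhood of $\rho$ in $D_m$. An equivariant $\xi$ with compact support in this neighborhood is $\sum_if_i\zeta_i$ with invariant $f_i\in C_c^\infty(D_m)$. It lies in $\mathfrak{L}$ by Proposition \ref{P-scalar}. A partition of unity gives the first assertion.

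Let $u_t$ be as in Theorem \ref{I-1}. For large $N$, each $u_{(i+1)/N}u_{i/N}^{-1}$ is the exponential of an equivariant element of $C_c^\infty(D_m,\kk)$. So $u_1$ is in the closure of $\Gamma_m(k)$.
\end{proof}

\begin{cor}\label{C-image}
A closed subset $Y\subset K$ is a Hausdorff limit of images of word maps $K^2\rightarrow K$ if and only if it is connected, contains $1$, and is preserved by $\Aut K$.
\end{cor}
\begin{proof}
Word images have these three properties, and they pass to limits. Conversely, use a Riemannian metric on $K$ preserved by $\Aut K$. The open $\varepsilon$-neighborhood of $Y$ is connected, so it contains a smooth path $\gamma:[0,1]\rightarrow K$ which starts at $1$ and passes within $\varepsilon$ of every point of $Y$. Take a ball $O\subset X_2$, a smooth section $s$ over $O$, and $f\in C_c^\infty(O)$ with image $[0,1]$. Define
\[ u_t((z,\alpha)s(x)):=\alpha(\gamma(tf(x))) \]
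over $O$, and $u_t:=1$ elsewhere. The image of $u_1$ is within $\varepsilon$ of $Y$, and Theorem \ref{I-1} applies.
\end{proof}

\section{The closure of $\Aut F_n$ in the diffeomorphism group}

Fix $n\geq3$ and $k\geq1$, and write $X:=X_n$ and $\Delta:=\Delta_n$. Let $\mathcal{G}$ be the closure of $\A_n(k)$ in $\Diff(K^n)$. It preserves $\mu$ and the closed set $K^n\setminus D_n$, and it commutes with $\Delta$. So it acts on $X$.

\subsection{The Lie algebra of the closure}

Let $\MM$ be the set of smooth vector fields on $K^n$ whose flows lie in $\mathcal{G}$. We use two standard approximations on a compact manifold. The flow of a sum is the limit of alternating products of the two flows. The flow of a time-dependent field is the limit of products of flows of its frozen values. Both converge in $C^\infty$, as one sees by applying them to the prolongations of the fields to jet bundles.

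Thus $\MM$ is a closed vector space of invariant divergence-free fields. It is stable under $\Aut F_n$ and under $\mathcal{G}$. Differentiating the action of a flow shows that it is a Lie algebra. Theorem \ref{T-word} provides two kinds of elements of $\MM$.

First, let $\xi\in C_c^\infty(D_{n-1},\kk)$ be equivariant. The flow
\[ (\rho_1,\ldots,\rho_n)\mapsto\big(\rho_1,\ldots,\rho_{n-1},\exp(t\xi(\rho_1,\ldots,\rho_{n-1}))\rho_n\big) \]
consists of limits of automorphisms $x_n\mapsto wx_n$ with $w\in\Gamma_{n-1}(k+1)$. So its generator lies in $\MM$. We call it a \emph{shear}. The same construction in the basis $x_1^\sigma,\ldots,x_n^\sigma$, for $\sigma\in\Aut F_n$, gives the \emph{$\sigma$-shears}.

Second, let $\xi\in C_c^\infty(D_n,\kk)$ be equivariant. Conjugating $\rho$ by $\exp(t\xi(\rho))$ does not change $\xi(\rho)$, so this defines a flow. It consists of limits of inner automorphisms by elements of $\Gamma_n(k+1)$. Hence $\MM$ contains every invariant field with compact support in $D_n$ which is tangent to the fibers of $q$.

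Each element of $\MM$ induces a divergence-free field on $X$. Let $\mm$ be the Lie algebra of these fields, and let $\mm_c$ be the ideal induced by the elements of $\MM$ with compact support in $D_n$. By the second construction,
\begin{equation}\label{eq-lift}
\begin{gathered}
 \text{an invariant field with compact support in $D_n$}\\
 \text{lies in $\MM$ if and only if its image lies in $\mm_c$.}
\end{gathered}
\end{equation}
Lifting by an invariant connection, we see that $\mm_c$ is closed under limits with supports in a fixed compact set.

\subsection{The action at a generic point}\label{Ss-gen}

For $\sigma\in\Aut F_n$, set
\[ p_\sigma(\rho):=(\rho(x_1^\sigma),\ldots,\rho(x_{n-1}^\sigma)). \]
By Lemma \ref{L-dense} there is $\rho$ with $p_\sigma(\rho)\in D_{n-1}$ for all $\sigma$. Fix it, and set $x:=q(\rho)$ and $T:=T_xX$.

Each $p_\sigma$ induces a submersion from a neighborhood of $x$ to $X_{n-1}$, denoted by the same letter. Let $E_\sigma\subset T$ be the kernel of its differential. It has dimension $d$ and consists of the values at $x$ of the $\sigma$-shears. If $A$ is a $\sigma$-shear and $f\in C^\infty(X_{n-1})$, then $(f\circ p_\sigma)A$ is again a $\sigma$-shear.

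We need a lemma of linear algebra. For $v\in T$ and $\phi\in T^*$, we regard $v\otimes\phi$ as an endomorphism of $T$.

\begin{lem}\label{L-lin}
Let $\mathcal{S}$ be a family of subspaces of $T$, all of the same dimension, with sum $T$ and intersection $0$. Then the spaces $E\otimes E^\perp$, $E\in\mathcal{S}$, generate the Lie algebra $\mathfrak{sl}(T)$.
\end{lem}
\begin{proof}
Let $\mathfrak{s}$ be the Lie algebra generated, and let $Y\in\End T$ be orthogonal to $\mathfrak{s}$ for the trace form. We must show that $Y$ is scalar. Orthogonality to $E\otimes E^\perp$ means $YE\subset E$.

For $E\neq E'$ in $\mathcal{S}$, choose $v'\in E'$ and $\phi\in E^\perp$ with $\phi(v')=1$. For $v\in E$ and $\psi\in E'^{\perp}$ we have
\[ [v\otimes\phi,\,v'\otimes\psi]=v\otimes\psi-\psi(v)\,v'\otimes\phi, \]
so $\psi(Yv)=\psi(v)\phi(Yv')$. Thus $Y$ is scalar on $E/(E\cap E')$. Since $E$ embeds in a finite sum of such quotients, $Y$ is diagonalizable on each $E$, and hence on $T$.

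For $v\in E$ and $\phi\in E^\perp$, the element $[Y,v\otimes\phi]$ is again orthogonal to $\mathfrak{s}$, so it is diagonalizable. It lies in $E\otimes E^\perp$, so its square is zero. Hence it vanishes. This means that $Y$ acts by one scalar on both $E$ and $T/E$. Being diagonalizable, $Y$ is scalar.
\end{proof}

\begin{lem}\label{L-iso}
Every element of $\mathfrak{sl}(T)$ is the linear part of a field in $\mm$ vanishing at $x$. The stabilizer of $x$ in $\mathcal{G}$ induces all of $\mathrm{SL}(T)$.
\end{lem}
\begin{proof}
The shears $(f\circ p_\sigma)A$ with $f(p_\sigma(x))=0$ have linear parts spanning $E_\sigma\otimes E_\sigma^\perp$. Permutations of the basis show that the $E_\sigma$ span $T$.

Let $v$ lie in all $E_\sigma$. It is represented by a variation $\rho_n\mapsto\exp(tY)\rho_n$ with $Y\in\kk$. For $w\in F_{n-1}$ the element $x_nw$ belongs to a basis, so $\chi_{x_nw}$ factors through some $p_\sigma$. Hence
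\[ \tr\big(\ad Y\cdot\Ad\rho_n\cdot\Ad\rho(w)\big)=0 \]
for all $w\in F_{n-1}$, and $Y=0$ by (\ref{eq-Burn}). Now Lemma \ref{L-lin} gives the first assertion. The second follows by taking flows.
\end{proof}

\begin{lem}\label{L-supp}
For every open neighborhood $O$ of $x$ there is $V\in\mm_c$ with support in $O$ and $V(x)\neq0$.
\end{lem}
\begin{proof}
Call an ideal of $\MM$ \emph{active} if its image in $\mm$ contains a field which is non-zero at $x$. By Lemma \ref{L-iso}, the values at $x$ of an active ideal fill $T$.

The intersection of two active ideals is active. Indeed, take a shear $A$ with $A(x)\neq0$, and a function $f$ pulled back by $p_{\mathrm{id}}$ with $f(x)=0$ and $df(x)\neq0$. Take $V$ and $V'$ in the two ideals with $(Vf)(x)=(V'f)(x)=1$. Then $[V',[V,f^2A]]$ lies in both ideals and has the value $2A(x)$ at $x$.

Next let $\rho'\in K^n\setminus\Delta\rho$. We claim that $p_\sigma(\rho')\notin\Delta_{n-1}p_\sigma(\rho)$ for some $\sigma$. Otherwise, after moving $\rho'$ by $\Delta$, we may assume that $\rho'=\rho$ on $F_{n-1}$. Moreover $\chi_{x_nw}(\rho')=\chi_{x_nw}(\rho)$ for all $w\in F_{n-1}$. By (\ref{eq-Burn}) this gives $\Ad\rho_n'=\Ad\rho_n$, so $\rho'\in\Delta\rho$, a contradiction.

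By the claim, some $\sigma$-shear is non-zero at $x$ and vanishes on an open neighborhood $U$ of $\rho'$. So the ideal of fields in $\MM$ vanishing on $U$ is active. Finitely many such sets $U$ cover the compact set $K^n\setminus q^{-1}(O)$. The intersection of the corresponding ideals provides $V$.
\end{proof}

\subsection{Divergence-free fields}

Let $\delta$ be the divergence operator from bivector fields on $X$ to vector fields. In coordinates in which the measure is Lebesgue measure, $(\delta\beta)^j=\sum_i\partial_i\beta^{ij}$. It commutes with Lie derivatives along divergence-free fields, and
\begin{equation}\label{eq-delta}
 \delta(A\wedge B)=[A,B] \qquad\text{for divergence-free $A$ and $B$.}
\end{equation}
We keep the point $x$ of Subsection \ref{Ss-gen}.

\begin{lem}\label{L-local}
There is an open neighborhood $O$ of $x$ such that, for every smooth bivector field $\beta$ on $O$, the field $\delta\beta$ is a limit in $C^\infty(O)$ of restrictions of elements of $\mm$.
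\end{lem}
\begin{proof}
Write $p:=p_{\mathrm{id}}$ and $E:=E_{\mathrm{id}}$. Let $v,v'\in T$ be linearly independent. Since $\dim T=(n-1)d\geq2d$, Lemma \ref{L-iso} gives $g,g'\in\mathcal{G}$ fixing $x$ with
\[ v\in g_*E, \qquad v'\in g'_*E, \qquad g_*E\cap g'_*E=0. \]
Then $(pg^{-1},pg'^{-1})$ embeds a neighborhood of $x$ in $X_{n-1}\times X_{n-1}$. By the Weierstrass theorem, on any small neighborhood of $x$ the products
\[ F=(f\circ pg^{-1})(f'\circ pg'^{-1}), \qquad f,f'\in C^\infty(X_{n-1}), \]
span a dense subspace of the smooth functions. Choose shears $A$ and $A'$ with $(g_*A)(x)=v$ and $(g'_*A')(x)=v'$. By (\ref{eq-delta}),
\[ \delta(F\cdot g_*A\wedge g'_*A')=\big[g_*((f\circ p)A),\ g'_*((f'\circ p)A')\big]\in\mm. \]
So the assertion holds for all multiples of $g_*A\wedge g'_*A'$ by smooth functions. Finitely many such bivector fields form a frame near $x$.
\end{proof}

\begin{pro}\label{P-exact}
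If $\beta$ is a smooth bivector field with compact support in $q(R_n)$, then $\delta\beta\in\mm_c$.
\end{pro}
\begin{proof}
Call a point of $X$ \emph{good} if the assertion holds for all $\beta$ with compact support in some neighborhood of it. The good points form an open set preserved by $\Aut F_n$. By Lemma \ref{L-red}(2) and a partition of unity, it suffices to show that $x$ is good.

Take $O$ from Lemma \ref{L-local}, and let $\mm_c(O)$ be the space of elements of $\mm_c$ supported in $O$. Since $\mm_c$ is an ideal of $\mm$, that lemma gives
\begin{equation}\label{eq-ideal}
 [\delta\gamma,\mm_c(O)]\subset\mm_c(O) \qquad\text{for every smooth bivector field $\gamma$ on $O$.}
\end{equation}
Take $V\in\mm_c(O)$ with $V(x)\neq0$ by Lemma \ref{L-supp}. As $V$ is divergence-free, there is a coordinate cube $Q\subset O$ around $x$ in which $V=\partial_1$ and the measure is Lebesgue measure. Let $y_1,\ldots,y_e$ be the coordinates; here $e=\dim X\geq6$.

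Let $\mathcal{P}$ be the space of bivector fields with compact support in $Q$, and set
\[ \mathcal{P}_0:=\{\beta\in\mathcal{P}\mid\delta\beta\in\mm_c\}. \]
Near any compact subset of $Q$, a polynomial divergence-free field $W$ agrees with some $\delta\gamma$. Since $\delta(L_W\beta)=[W,\delta\beta]$, it follows from (\ref{eq-ideal}) that the Lie algebra of these fields acts on $\mathcal{P}/\mathcal{P}_0$.

The kernel of this action contains $\partial_1$, because $\delta(L_{\partial_1}\beta)=[V,\delta\beta]\in\mm_c$ by (\ref{eq-ideal}). The kernel is an ideal, and
\[ [\partial_i,y_i\partial_j]=\partial_j, \qquad [\partial_i,y_i^2\partial_j]=2y_i\partial_j \qquad (i\neq j). \]
So it contains all constant fields and $\mathfrak{sl}(e,\R)$. Integration identifies $\mathcal{P}/\sum_iL_{\partial_i}\mathcal{P}$ with the standard $\mathfrak{sl}(e,\R)$-module $\Lambda^2\R^e$, which has no non-zero trivial quotient. Hence $\mathcal{P}=\mathcal{P}_0$.
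\end{proof}

\begin{thm}\label{T-main}
Every invariant divergence-free vector field with compact support in $R_n$ belongs to $\MM$. Consequently, Theorem \ref{I-2} holds.
\end{thm}
\begin{proof}
By Lemma \ref{L-red}(1), and since $\Delta$ has finitely many components, the manifold $q(R_n)$ has finite fundamental group. By Poincar\'e duality, with coefficients in the orientation bundle, its compactly supported divergence-free fields modulo the $\delta\beta$ with $\beta$ of compact support form the space $H_1(q(R_n),\R)=0$. So the first assertion follows from Proposition \ref{P-exact} and (\ref{eq-lift}).

An isotopy as in Theorem \ref{I-2} is generated by a time-dependent field of this kind, so $\Phi_1\in\mathcal{G}$. Since $k$ is arbitrary, the assertion for $\mathcal{E}_n(k)$ follows from Theorem \ref{T-HS}.
\end{proof}

\subsection{The case of Fricke characters}

In this subsection $K=\SU(2)$. A proper closed subgroup of $K$ either lies in the normalizer of a maximal torus, or is a binary polyhedral group whose elements have order at most $10$.

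\begin{lem}\label{L-RD}
We have $R_n=D_n$.
\end{lem}
\begin{proof}
Assume $\rho\in D_n\setminus R_n$. Since $n\geq3$, no two members of a basis of $F_n$ generate a dense subgroup. If one member has an image of order greater than $10$, or of infinite order, then all the others normalize the maximal torus containing it. This contradicts density. So all primitive elements have images of finite order.

By Horowitz \cite{Ho1}, every $\tr w$ is an integral polynomial in the traces of the primitive elements $x_{i_1}\cdots x_{i_l}$ with $i_1<\cdots<i_l$. Hence all $\tr\rho(w)$ are integers of one totally real number field $L$, and the $L$-span of $\rho(F_n)$ is a quaternion algebra over $L$.

Choose $\rho_i$ and $\rho_j$ which do not commute. They generate a non-dense subgroup, and $\rho_i$, $\rho_j$, $\rho_i\rho_j$ have finite order, so this subgroup is finite. Since $\mathrm{SL}(2,\R)$ has no non-abelian finite subgroup, the quaternion algebra is definite at every real place. Thus all conjugates of all $\tr\rho(w)$ lie in $[-2,2]$. Only finitely many traces can then occur, contrary to density.
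\end{proof}

\begin{thm}\label{T-SU2}
For a smooth vector field $V$ on $\SU(2)^n$, the following are equivalent.
\begin{enumerate}
\item The flow of $V$ lies in the closure of $\A_n(k)$.
\item The flow of $V$ lies in the closure of $\Aut F_n$.
\item The field $V$ is invariant, is divergence-free, and vanishes to infinite order on $K^n\setminus D_n$.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly (1) implies (2).

Assume (2). The flow preserves $\mu$ and commutes with $\Aut K$. It preserves the finite set $Z^n$, and so fixes it pointwise. Automorphisms close to an element of the flow therefore fix $Z^n$ pointwise, and hence commute with the action of $Z^n$. Thus $V$ is invariant and divergence-free.

Now let $\rho$ have finite image $H$. After a conjugation, the entries of $H$ lie in a cyclotomic field $L$. The Galois conjugates of $\rho$ are again points of $K^n$, because complex conjugation is central in the Galois group. Fix $l$. The Taylor polynomial of order $l$ of a word map at $\rho$, in the coordinates $\rho_i\exp Y_i$, is an integral combination of the finitely many maps
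\[ \tfrac{1}{l!}\,h_0Y_{i_1}h_1\cdots Y_{i_j}h_j, \qquad j\leq l,\quad h_0,\ldots,h_j\in H. \]
Regard it as a complex polynomial on $\mathfrak{sl}(2,\C)^n$. Its coefficients lie in a fixed finitely generated additive subgroup of $L$, and the coefficients at the Galois conjugates of $\rho$ are their conjugates. Such a subgroup is discrete in $L\otimes_{\Q}\R$. Hence the tuples of $l$-jets of word maps at the conjugates of $\rho$ lie in a closed discrete set.

It follows that the $l$-jet of the flow at $\rho$ is constant in time, for every $l$. So $V$ vanishes to infinite order at $\rho$. By the list of closed subgroups, representations with finite image are dense in $K^n\setminus D_n$. This proves (3).

Assume (3). We use two results of Aizenbud and Gourevitch. On an open semialgebraic subset of a compact Nash manifold, the Schwartz forms are the smooth forms vanishing to infinite order on the complement, and the compactly supported forms are dense among them \cite{AG1}. The complex of Schwartz forms computes cohomology with compact supports \cite{AG2}.

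Contracting $V$ with the volume form gives a closed Schwartz form of degree $3n-1$ on $D_n$. By Lemmas \ref{L-red} and \ref{L-RD},
\[ H_c^{3n-1}(D_n,\R)\cong H_1(D_n,\R)=0. \]
So this form is $d\omega$ for a Schwartz form $\omega$. Approximating $\omega$ by compactly supported forms, we obtain $V$ as a limit of divergence-free fields with compact support in $D_n=R_n$. Averaging over $\Delta$ makes them invariant. Now Theorem \ref{T-main} gives (1).
\end{proof}

Together with Theorem \ref{T-HS}, this proves Theorem \ref{I-3}.

\section{The unitary representations of $\Aut F_n$}

We return to general $K$, with $n\geq3$ and $k\geq1$.

\subsection{The closure in measure}

Consider the group of invertible measure-preserving transformations of $K^n$ modulo null sets, with the topology of convergence in measure. Let $\mathcal{C}$ be the centralizer of $\Delta$, and let $\mathcal{W}\subset\mathcal{C}$ be the closure of $\A_n(k)$. A Borel section of $q$ identifies $K^n$ with $\Delta\times X$ up to a null set. Then $\mathcal{C}$ consists of the maps
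\begin{equation}\label{eq-skew}
 (\theta,x)\mapsto(\theta\gamma(x),\psi(x)),
\end{equation}
where $\gamma:X\rightarrow\Delta$ is measurable and $\psi$ is an invertible measure-preserving transformation of $X$.

The next lemma is well known; compare \cite{BG}.

\begin{lem}\label{L-cube}
On an open cube of dimension at least $2$, the flows of smooth compactly supported divergence-free fields generate a dense subgroup of the group of invertible measure-preserving transformations.
\end{lem}
\begin{proof}
Permutations of dyadic subcubes by translations are dense \cite{Hal}. They are products of exchanges of adjacent cubes, and such an exchange is a product of three half-turns of rectangular boxes in a coordinate plane.

For the box $[-a,a]\times[-b,b]\times B$, set $H:=(y_1/a)^{2j}+(y_2/b)^{2j}$. The orbits of its Hamiltonian field in the $(y_1,y_2)$-plane are centrally symmetric. Rescale the field by a function of $H$ so that all non-constant orbits have period $2$. Cut it off by a function of $H$ and the remaining coordinates, supported in $0<H<1$ and in the interior of $B$. As $j\rightarrow\infty$ and the cut-off tends to $1$, the time-one map tends in measure to the half-turn.
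\end{proof}

\begin{thm}\label{T-weak}
We have $\mathcal{W}=\mathcal{C}$.
\end{thm}
\begin{proof}
A \emph{slice} is a Borel map $s:I\rightarrow R_n$, with $I\subset[0,1]$, such that $q\circ s$ is a measure-preserving bijection onto its image. For two slices $s,s'$ on $I$ with disjoint projections to $X$, let $(s\ s')\in\mathcal{C}$ exchange $\theta s(t)$ and $\theta s'(t)$ for all $\theta\in\Delta$ and $t\in I$, and fix all other points.

\vspace{0.5em}
{\bf Step 1.} \emph{Every $(s\ s')$ lies in $\mathcal{W}$.}
Let $Q\subset q(R_n)$ be a cube in a measure-preserving chart, and let $s_0$ be a smooth section over $Q$. We call the open set $\Delta^\circ s_0(Q)$ a \emph{box}, where $\Delta^\circ$ is the identity component.

Use $s_0$ to trivialize $q$ over $Q$, and consider maps (\ref{eq-skew}) supported over $Q$. Those with $\gamma=1$ lie in $\mathcal{W}$ by Lemma \ref{L-cube} and Theorem \ref{T-main}. So do those with $\psi=\mathrm{id}$ and $\gamma(Q)\subset\Delta^\circ$, since $\gamma$ is a limit in measure of maps $\exp\xi$ with $\xi$ smooth of compact support. Hence $(s\ s')\in\mathcal{W}$ if $s$ and $s'$ take values in one box.

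In general we may cut $I$ into countably many pieces and treat them separately, because $\mathcal{W}$ is closed. So assume that each of $s$ and $s'$ takes values in a box. Since $R_n$ is connected, these two boxes are joined by a finite chain of boxes in which consecutive ones meet. After cutting $I$ into sufficiently small pieces, we can choose slices $s_1,\ldots,s_l$ in the consecutive intersections so that $s,s_1,\ldots,s_l,s'$ have pairwise disjoint projections. Then $(s\ s')$ lies in the group generated by $(s\ s_1),(s_1\ s_2),\ldots,(s_l\ s')$.

\vspace{0.5em}
{\bf Step 2.} \emph{These involutions generate a dense subgroup of $\mathcal{C}$.}
Let $\Psi\in\mathcal{C}$. Divide $X$ into sets $Y_1,\ldots,Y_N$ of measure $1/N$. Suppose that $\Psi$ is the identity over $Y_1,\ldots,Y_{i-1}$, where $i\leq N-2$. Choose a slice $s$ over $Y_i$. There is room in $Y_i\cup\cdots\cup Y_N$ for a slice $s'$ whose projection misses those of $s$ and $\Psi s$. Then $(s\ s')(\Psi s\ s')\Psi$ is the identity over $Y_1,\ldots,Y_i$. By induction, $\Psi$ agrees with an element of $\mathcal{W}$ outside a set of measure $2/N$.
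\end{proof}

\subsection{The irreducible decomposition}

With $\mathcal{H}_\tau$ as in Theorem \ref{I-4}, the Peter-Weyl theorem gives
\[ L^2(K^n)\cong\C\oplus\bigoplus_\tau V_\tau^*\otimes\mathcal{H}_\tau. \]

\begin{thm}\label{T-irr}
The $\mathcal{H}_\tau$ are irreducible and pairwise inequivalent representations of $\A_n(k)$.
\end{thm}
\begin{proof}
The action of $\mathcal{C}$ on $L^2(K^n)$ is strongly continuous. By Theorem \ref{T-weak} it suffices to prove the assertion for $\mathcal{C}$. Identify $\mathcal{H}_\tau$ with $L^2(X,V_\tau)$ if $\tau\neq1$, and $\mathcal{H}_1$ with the functions of mean zero on $X$. Composition with (\ref{eq-skew}) sends $f$ to $\tau(\gamma)\cdot(f\circ\psi)$. The constant maps $\gamma$ form a copy of $\Delta$ in $\mathcal{C}$, under which the spaces $\mathcal{H}_\tau$ are isotypic of different types. So they are inequivalent.

Let $\tau\neq1$. For a Borel set $Y\subset X$, take $\psi=\mathrm{id}$, and let $\gamma$ be $1$ on $Y$ and a constant $\theta$ elsewhere. The average of these operators over $\theta\in\Delta$ is multiplication by the indicator function of $Y$. Hence the von Neumann algebra generated by $\mathcal{C}$ contains $L^\infty(X)\otimes\End V_\tau$. An operator in its commutant is thus multiplication by a function. This function is preserved by every $\psi$, so it is constant.

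For $\tau=1$, take a generating sequence of nested partitions of $X$ into $2^j$ sets of equal measure. The step functions of mean zero for the $j$-th partition form the irreducible standard representation of a symmetric group contained in $\mathcal{C}$. The compression to this space of an operator in the commutant is therefore scalar. These spaces increase and have dense union, so the operator is scalar.
\end{proof}

Finally, let $K=\SU(2)$. Let $\mathcal{F}$ be the completion of $\mathfrak{X}_{\Q}(F_n)\otimes\C$ in $L^2(K^n)$. It is the space of conjugation-invariant $L^2$-functions.

\begin{cor}\label{C-three}
For $n\geq3$, the space $\mathcal{F}$ is the sum of three inequivalent irreducible representations of $\Out F_n$. They are:
\begin{enumerate}
\item the constants;
\item the functions of mean zero in the closed span of the $\tr w$ with $w$ trivial in $H_1(F_n,\Z/2\Z)$;
\item the closed span of the remaining Fricke characters.
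\end{enumerate}
\end{cor}
\begin{proof}
Here $\Delta=\{\pm1\}^n\times\mathrm{SO}(3)$. So $\mathcal{F}$ is the sum of the constants and the $\mathcal{H}_\tau$, where $\tau$ runs over the characters of $\{\pm1\}^n$. These characters correspond to the elements of $H_1(F_n,\Z/2\Z)$, and $\tr w$ transforms by the class of $w$. By Theorem \ref{T-irr}, every closed subspace preserved by $\Out F_n$ is a sum of some of these pieces. The group $\Out F_n$ preserves the constants and $\mathcal{H}_1$, and permutes the other pieces transitively.
\end{proof}

\end{document}
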